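\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\E}{\mathbb{E}}
\let\le\leqslant
\let\ge\geqslant

\title{Optimal sorting with forbidden comparisons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the generalised sorting problem, $n$ elements must be sorted by comparing only the pairs that are edges of a given graph, under the promise that these pairs determine the order. We give a randomised algorithm that solves this problem on every graph with $O(n\log n)$ expected comparisons, in expected polynomial time. On graphs with $m$ edges it makes $O(n\log(2+m/n))$ expected comparisons. Both bounds are optimal up to a constant factor. They improve on the bound $\tilde O(n^{3/2})$ of Huang, Kannan and Khanna and the bound $\tilde O(\sqrt{mn})$ of Kuszmaul and Narayanan.
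\end{abstract}

\section{Introduction}\label{sec:intro}

Classical sorting algorithms take for granted that any two elements can be compared. This is not always so. A familiar example is a pile of nuts and bolts, where a nut can be tried against a bolt, but not against another nut~\cite{ABFKNO}. In this example the restriction turns out to be harmless, as $O(n\log n)$ comparisons\footnote{We write $\log$ for the logarithm in base 2 and $\ln$ for the natural logarithm. The notation $\tilde O$ hides powers of $\log n$.} still suffice~\cite{KMS}. But what happens when the set of allowed pairs has no structure at all?

Here is the precise setting. We are given a graph $G=(V,E)$ with $n$ vertices and $m$ edges. The edges carry a hidden acyclic orientation, and a \emph{query} reveals the direction of one edge. In the \emph{generalised sorting problem}, also known as sorting with forbidden comparisons, we are promised that the orientation contains a directed Hamiltonian path, and we have to find it. The promise says exactly that the allowed comparisons determine a linear order on $V$.

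Each query returns one bit, which gives a lower bound. Split $V$ into consecutive groups of $d$ vertices (the last may be smaller), and join two vertices if their groups are equal or consecutive. This graph has $O(dn)$ edges, and every way of ordering the vertices within the groups satisfies the promise. There are at least $(d!)^{\lfloor n/d\rfloor}$ such ways, so we obtain the following.

\begin{observation}\label{obs:lower}
For all $2\le d\le n$, there is an $n$-vertex graph with $O(dn)$ edges on which generalised sorting requires $\Omega(n\log d)$ expected queries.
\end{observation}

The central question about this problem is whether the counting bound can be met on every graph. The problem is a special case of sorting with priced information, which was raised by Charikar, Fagin, Guruswami, Kleinberg, Raghavan and Sahai~\cite{CFGKRS}. Huang, Kannan and Khanna~\cite{HKK} gave the first subquadratic algorithm, which is randomised and makes $\tilde O(n^{3/2})$ queries. Kuszmaul and Narayanan~\cite{KN} refined this to $\tilde O(\sqrt{mn})$. As far as we know, the exponent $3/2$ has not been lowered for general graphs. Optimal bounds were known in special cases, notably $O(n\log(np))$ when $G$ consists of the hidden path together with independent random edges of probability $p$~\cite{KN}.

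We answer the question for randomised algorithms.

\begin{theorem}\label{thm:main}
There is a randomised algorithm for generalised sorting that is always correct, runs in expected polynomial time, and makes $O(n\log(2+m/n))$ expected queries on every input. In particular, it makes $O(n\log n)$ expected queries.
\end{theorem}

By Observation~\ref{obs:lower}, this is optimal at every edge density. We deduce Theorem~\ref{thm:main} from two more general results, neither of which needs the promise.

\subsubsection*{Approximate orientations}

Without the promise, every edge may have to be queried. For instance, if all edges of a complete bipartite graph point the same way, then any single edge can be reversed without creating a cycle. Our main technical result shows that this difficulty disappears once we allow a near-linear number of mistakes.

\begin{theorem}\label{thm:approx}
Let $G$ be any graph with any hidden acyclic orientation. With $O(n\log(2+m/n))$ expected queries, and in expected polynomial time, one can compute an orientation of $G$ that differs from the hidden one on $O(n\log(2+m/n))$ edges in expectation.
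\end{theorem}

Lu, Ren, Sun and Zhang~\cite{LRSZ} showed that, given an orientation with $r$ mistakes, generalised sorting can be done with $O(n\log n+r)$ queries. Theorem~\ref{thm:approx} supplies such an orientation at no asymptotic extra cost.

\subsubsection*{Posets of bounded width}

The \emph{width} of an acyclic orientation is the largest size of a set of vertices no two of which are joined by a directed path. Generalised sorting is the case of width 1, so the next result contains Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:width}
There is a randomised algorithm that always recovers the hidden orientation, runs in expected polynomial time, and makes $O(kn\log(2+m/n))$ expected queries if the orientation has width $k$. It does not need to know $k$.
\end{theorem}

This improves on the bound $\tilde O(kn+n^{3/2})$ of Jiang, Wang, Zhang and Zhang~\cite{JWZZ}. A linear dependence on $k$ is unavoidable. Indeed, take $n/k\ge2$ layers of $k$ vertices, with all arcs from each layer to the next. Any one arc can be reversed without creating a cycle, so all of them must be queried.

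\subsubsection*{Witnesses}

Our starting point is the comparability labelling scheme of Bonamy, Esperet, Groenland and Scott~\cite[Section 4]{BEGS}. They choose a small set of elements of a poset, which we call \emph{witnesses}, and record how every element compares with them. A pair with many elements in between has a witness in between, and is then settled by transitivity. The pairs that escape are locally sparse.

We use this idea to locate the mistakes in a guessed orientation, with two changes. First, the witnesses are sampled from the endpoints of the mistakes themselves. Suppose that we guessed $y<x$, whereas in fact $x<y$. If $y$ is below all its adjacent witnesses, then so is $x$. In contrast, a typical lower neighbour $z$ of $x$ has an adjacent witness $w$ with $z<w<x$. So $y$ stands out when the neighbours of $x$ are ranked by their first witness. Second, we may be unable to compare the witnesses with each other. We show that an order consistent with a somewhat larger sample of mistakes can replace the true order.

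Several other ingredients are borrowed. Describing a sparse superset of an unknown set by a small sample of it is in the spirit of graph containers~\cite{KW} and of sample compression (see~\cite[Chapter 30]{SB}). Our symmetry arguments are instances of backwards analysis~\cite{Seidel}. Random sampling and predicted orientations already appear in~\cite{HKK,KN}, and the last stage of our algorithm is a variant of the algorithm of~\cite{LRSZ}.

\paragraph{Organisation of the paper}
Section~\ref{sec:prelims} contains notation and two standard lemmas. The witness argument is given in Section~\ref{sec:witness}, and is iterated in Section~\ref{sec:approx} to prove Theorem~\ref{thm:approx}. In Section~\ref{sec:finish} we correct the remaining mistakes and obtain Theorems~\ref{thm:width} and~\ref{thm:main}. Section~\ref{sec:ccl} lists some questions.

\section{Preliminaries}\label{sec:prelims}

The graph $G$, its number $n$ of vertices and the hidden orientation are fixed from now on. All constants implicit in $O(\cdot)$ are absolute. We write $[d]=\{1,\dots,d\}$, and view a linear order as an injective map to the integers. We will use the inequality
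\begin{equation}\label{eq:binom}
p(1-p)^a\le \frac1{a+1}\qquad (0\le p\le1,\ a\in\mathbb Z_{\ge0}),
\end{equation}
which holds because $(a+1)p(1-p)^a$ is a binomial probability.

\subsection{Guesses and Filters}

A \emph{guess} is a set $H$ of arcs obtained by orienting some of the edges of $G$. It may contain directed cycles. An arc $(y,x)$ has \emph{tail} $y$ and \emph{head} $x$. It is \emph{right} if it agrees with the hidden orientation, and \emph{wrong} otherwise. We write $r(H)$ for the number of wrong arcs in $H$. Our algorithms do not know this number.

An \emph{$(\varepsilon,A,B)$-filter} is a randomised procedure that, given any guess $H$, makes some queries and returns a subset $H'\subseteq H$ such that
\[
\E|H'|\le \varepsilon|H|+A\cdot r(H)
\qquad\text{and}\qquad
\E\, r(H\setminus H')\le \varepsilon\cdot r(H)+Bn.
\]
Thus a filter gathers most of the wrong arcs in a small set. The \emph{cost} of a procedure is its expected number of queries, maximised over all inputs and hidden orientations. Every call uses fresh randomness, so the bounds above can be composed by taking conditional expectations.

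\subsection{Counting and Learning Orders}

The following bound is well known.

\begin{lemma}\label{lem:acyclic}
A graph with at most $s$ vertices and at most $P$ edges has at most $(1+2P/s)^s$ acyclic orientations.
\end{lemma}
\begin{proof}
If two distinct orientations have the same out-degrees, then the arcs of the first that are reversed in the second form a non-empty digraph with equal in- and out-degrees, which contains a directed cycle. An acyclic orientation is therefore determined by its out-degrees, so there are at most $\prod_v(1+\deg v)$ of them. Add isolated vertices until there are $s$ vertices, and apply the AM--GM inequality.
\end{proof}

We also need the Vapnik--Chervonenkis bound in the following form, which follows from symmetrisation and Massart's lemma.

\begin{lemma}[Lemmas 26.2 and 26.8 in~\cite{SB}]\label{lem:vc}
Let $\mathcal F$ be a family of $\{0,1\}$-valued functions on a finite probability space, and let $\bar f$ denote the mean of $f$. Suppose that $\mathcal F$ has at most $\Pi$ distinct restrictions to any sequence of $t$ points. If $\omega_1,\dots,\omega_t$ are independent random points, then
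\[
\E\max_{f\in\mathcal F}\Big(\bar f-\frac1t\sum_{j=1}^t f(\omega_j)\Big)\le\sqrt{\frac{8\ln\Pi}{t}}.
\]
\end{lemma}

\section{Locating Wrong Arcs with Witnesses}\label{sec:witness}

The following filter is the core of the paper. Note that its cost does not depend on $J$.

\begin{theorem}\label{thm:filter}
There is an absolute constant $c$ such that, for every integer $J\ge2$, there is a $(1/J,J^c,J^c)$-filter of cost $O(n)$ that runs in expected polynomial time.
\end{theorem}

\begin{proof}
Put $K=28J$. Let $H$ be a guess and let $R$ be its set of wrong arcs. In this proof we write $m=|H|$, $r=|R|$ and $d=\lceil m/n\rceil\le n$. We will \emph{mark} some arcs and return the marked set. If $d<K^{20}$ we mark nothing, which leaves at most $K^{20}n$ wrong arcs unmarked. So assume that $d\ge K^{20}$. In particular, $m\le nd\le2m$.

We first bound the degrees. Divide the arcs entering each vertex into groups of size $d$, with at most one smaller group, and give each group its own copy of the vertex. Do the same, with new copies, for the arcs leaving each vertex. Now all arcs of $H$ go from a set $Y$ of tails to a disjoint set $X$ of heads, where $|X|,|Y|\le2n$ and all degrees are at most $d$. The hidden orientation is still acyclic, since a directed cycle on the copies would project to a closed directed walk. We work in this bipartite graph for the rest of the proof, and we number the neighbours of each head arbitrarily.

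Let $r_v$ be the number of wrong arcs incident with $v\in X\cup Y$. Call $v$ \emph{heavy} if $r_v\ge d/K^4$, and \emph{light} otherwise. We first deal with the wrong arcs whose head is light.

\begin{claim}\label{cl:light}
At cost $O(n)$, we can mark at most $14m/K$ arcs in expectation, so that the expected number of unmarked wrong arcs with a light head is at most $5r/K+K^{20}n$.
\end{claim}

\begin{proof}
For every head $x$, choose $K^3$ independent uniform indices in $[d]$. Call $x$ \emph{quiet} if there is no chosen index $u$ such that $x$ has a $u$-th neighbour and the arc from this neighbour is wrong. This can be checked with $K^3$ queries, which we make only when needed. The head $x$ is quiet with probability $(1-r_x/d)^{K^3}$. Hence a light head is quiet with probability at least $1-1/K$, and by~\eqref{eq:binom} every head satisfies
\begin{equation}\label{eq:quiet}
r_x\cdot\Pr(x\text{ is quiet})\le d/K^3.
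\end{equation}
Set
\[
s_0=\Big\lfloor\frac n{Kd}\Big\rfloor,\qquad s=\Big\lceil\frac{K^2n}d\Big\rceil,\qquad t=K^6s.
\]
Then $s\le2K^2n/d$ and $s_0+s+t\le K^9n/d$. The procedure has four steps.

\begin{enumerate}
\item Query $n$ independent uniform arcs of $H$. If fewer than $s_0+s+t$ of these draws are wrong, stop without marking anything. Otherwise keep the first $s_0+s+t$ wrong draws. Say that a tail is \emph{discarded} if it is adjacent to the head of one of the first $s_0$ of them. Denote the other draws kept by $e_i=(y_i,x_i)$, for $i\in[s+t]$.

\item Let $F$ be the set of arcs of $H$ of the form $(y_j,x_i)$, where $i,j\in[s+t]$ and $y_j$ is not discarded. Query these arcs. From these answers alone, compute by a fixed deterministic rule a linear order $\pi$ on $X\cup Y$ that agrees with them.

\item The \emph{witnesses} are the quiet heads among $x_1,\dots,x_s$. Let $W(y)$ be the set of witnesses adjacent to a tail $y$. For any linear order $\sigma$ on $X\cup Y$, let $w_\sigma(y)$ be the first element of $W(y)$ in $\sigma$, and put $h_\sigma(y)=\sigma(w_\sigma(y))$. If $W(y)$ is empty, put $h_\sigma(y)=\infty$. Say that $y$ is \emph{$\sigma$-accepted} if
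\begin{itemize}
\item $y$ is not discarded,
\item $|W(y)|\le K^3$, and
\item either $W(y)$ is empty or the arc $(y,w_\sigma(y))$ is right.
\end{itemize}
Find the witnesses and the $\pi$-accepted tails.

\item Mark every arc whose tail is not $\pi$-accepted. In addition, for each head $x$, consider the arcs $(y,x)$ with $y$ $\pi$-accepted, and mark $\lfloor d/K\rfloor$ of them with the largest values of $h_\pi(y)$ (or all of them, if there are fewer).
\end{enumerate}

If $r\ge K^{20}n$, then the number of wrong draws in Step 1 is binomial with mean $\mu\ge r/d\ge K^{20}n/d$. By Chebyshev's inequality we then stop with probability at most $4/\mu\le1/K$. So, whatever the value of $r$, stopping contributes at most $r/K+K^{20}n$ to the expected number of unmarked wrong arcs. From now on we condition on not stopping. The draws that we keep are then independent and uniform in $R$, and independent of the indices that define quietness.

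\medskip\noindent\emph{The number of queries.}
For a tail $y$, let $p_y$ be the probability that $y$ is adjacent to the head of a uniform arc of $R$. Let $i\ne j$. Given $y_j=y$, the probability that $y$ is adjacent to $x_i$ and is not discarded equals $p_y(1-p_y)^{s_0}$, which is at most $Kd/n$ by~\eqref{eq:binom}. The arcs $e_j$ are already known. So the expected number of queries in Step 2 is at most
\[
(K^9n/d)^2\cdot Kd/n=K^{19}n/d\le n.
\]
Step 3 needs at most $sK^3\le n$ queries to find the witnesses, and at most one further query per tail. The total is $O(n)$.

\medskip\noindent\emph{The number of marked arcs.}
At most $s_0d\le n/K$ tails are discarded, and at most $sd/K^3\le2n/K$ tails have $|W(y)|>K^3$. Any other tail that is not $\pi$-accepted is joined to a witness by a wrong arc. By~\eqref{eq:quiet}, the expected number of such arcs is at most $sd/K^3\le2n/K$. Hence the expected number of marked arcs is at most
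\[
d\cdot 5n/K+2n\cdot d/K\le14m/K.
\]

\noindent\emph{The wrong arcs that are missed.}
For each linear order $\sigma$ we define a function $f_\sigma\colon R\times[d]\to\{0,1\}$. For $e=(y,x)\in R$ and $u\in[d]$, put $f_\sigma(e,u)=1$ if and only if $x$ is quiet, $x$ has a $u$-th neighbour $z$, both $y$ and $z$ are $\sigma$-accepted, and $h_\sigma(z)\ge h_\sigma(y)$. Let $\bar f_\sigma$ be the mean of $f_\sigma$ under the uniform distribution.

Suppose that $e=(y,x)\in R$ is unmarked and $x$ is quiet. Then $y$ is $\pi$-accepted, and $x$ has $\lfloor d/K\rfloor$ other $\pi$-accepted neighbours $z$ with $h_\pi(z)\ge h_\pi(y)$. Counting $y$ as well, we have $f_\pi(e,u)=1$ for more than $d/K$ values of $u$. So there are at most $Kr\bar f_\pi$ such arcs $e$. We will prove that
\begin{equation}\label{eq:mean}
\E\bar f_\pi\le3/K^2.
\end{equation}
For the analysis only, draw independent uniform indices $u_{s+1},\dots,u_{s+t}\in[d]$.

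We first bound $f_\pi$ on the sample. Fix $j$ with $s<j\le s+t$, and let $I=[s]\cup\{j\}$. For $z\in Y$ and $i\in I$, let $\mathcal E_i(z)$ be the event that $x_i$ is a quiet neighbour of $z$, and that $\pi(x_i)<\pi(x_{i'})$ for every $i'\in I\setminus\{i\}$ such that $x_{i'}$ is a quiet neighbour of $z$. For fixed $z$ these $s+1$ events are disjoint. They are also equally likely, because permuting $e_1,\dots,e_{s+t}$ preserves their distribution and changes neither $F$ nor $\pi$. Hence $\Pr(\mathcal E_j(z))\le1/(s+1)$.

Now suppose that $f_\pi(e_j,u_j)=1$, and let $z$ be the $u_j$-th neighbour of $x_j$. As $y_j$ is not discarded, the wrong arc $e_j$ lies in $F$, and so $\pi(x_j)<\pi(y_j)$. If $W(y_j)$ is non-empty, then the arc $(y_j,w_\pi(y_j))$ also lies in $F$, and it is right. So $\pi(y_j)<h_\pi(y_j)$, which holds trivially if $W(y_j)$ is empty. Altogether,
\[
\pi(x_j)<\pi(y_j)<h_\pi(y_j)\le h_\pi(z),
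\]
and therefore $\mathcal E_j(z)$ occurs. Since $u_j$ is independent of everything else,
\begin{equation}\label{eq:sample}
\E f_\pi(e_j,u_j)\le\frac1d\sum_{z\in Y}\Pr(\mathcal E_j(z))\le\frac{2n}{(s+1)d}\le\frac2{K^2}.
\end{equation}

We next pass from the sample to the mean. Condition on the set of quiet heads, on the set of discarded tails, and on $e_1,\dots,e_s$. This fixes all the functions $f_\sigma$, while the $t$ points $(e_j,u_j)$ with $j>s$ remain independent and uniform in $R\times[d]$. At any given point, either $f_\sigma$ vanishes for all $\sigma$, or its value depends only on the order that $\sigma$ induces on a set $W(y)\cup W(z)$ of at most $2K^3$ witnesses. The values at $t$ given points are thus determined by the orientation that $\sigma$ induces on a fixed graph with at most $s$ vertices and at most $2K^6t=2K^{12}s$ edges. By Lemma~\ref{lem:acyclic}, there are at most $(1+4K^{12})^s$ possibilities. Lemma~\ref{lem:vc} gives
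\[
\E\max_\sigma\Big(\bar f_\sigma-\frac1t\sum_{j=s+1}^{s+t}f_\sigma(e_j,u_j)\Big)
\le\sqrt{\frac{8\ln(1+4K^{12})}{K^6}}\le\frac1{K^2},
\]
where we used $K\ge56$. The maximum includes $\sigma=\pi$. Removing the conditioning and using~\eqref{eq:sample}, we obtain~\eqref{eq:mean}.

In expectation, we therefore miss at most $3r/K$ wrong arcs with a quiet head, and there are at most $r/K$ wrong arcs whose head is light but not quiet. Adding the contribution of stopping in Step 1 proves the claim.
\end{proof}

Reversing both the guess and the hidden orientation exchanges heads and tails, and preserves the set of wrong arcs. So Claim~\ref{cl:light} also holds for the wrong arcs with a light tail. The remaining wrong arcs can be found by exploring around a random sample.

\begin{claim}\label{cl:heavy}
At cost $O(n)$, we can mark at most $3K^{10}r$ arcs in expectation, so that the expected number of unmarked wrong arcs with two heavy ends is at most $2r/K$.
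\end{claim}

\begin{proof}
Query each arc independently with probability $1/d$. Say that a tail is \emph{hit} if one of its wrong arcs is queried in this way. A tail $y$ is hit with probability $1-(1-1/d)^{r_y}$, which lies between $r_y/(2d)$ and $r_y/d$. In particular, at most $r/d$ tails are hit in expectation.

If more than $n/K^{10}$ tails are hit, mark all arcs. By Markov's inequality this has probability at most $K^{10}r/(nd)$, so it contributes at most $K^{10}r$ to the expected number of marked arcs. Otherwise, in a second round, query each arc whose tail is hit independently with probability $2K^{10}/d$. Whenever such an arc is wrong, mark all arcs with the same head. The expected number of queries in the second round is at most $\min(2n,2K^{10}r/d)$, and each of them leads to at most $d$ marks. This proves the bounds on the cost and on the number of marked arcs.

Marking all arcs misses nothing, so to bound the number of missed arcs we may pretend that the second round is always run. Let $x$ be a heavy head, and let $b_x$ be the number of wrong arcs that enter $x$ from heavy tails. The heads with $b_x<r_x/K$ account for at most $r/K$ such arcs in total. For any other heavy head we have $b_x\ge d/K^5$. Each of its $b_x$ arcs is queried in the second round with probability at least
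\[
\frac1{2K^4}\cdot\frac{2K^{10}}d=\frac{K^6}d.
\]
These events are independent, since the tails are distinct. So the arcs entering $x$ stay unmarked with probability at most $e^{-K}\le1/K$.
\end{proof}

We apply Claim~\ref{cl:light}, its version for tails, and Claim~\ref{cl:heavy}, and return the set $H'$ of all marked arcs. Then
\[
\E|H'|\le28m/K+3K^{10}r
\qquad\text{and}\qquad
\E\,r(H\setminus H')\le12r/K+2K^{20}n.
\]
As $K=28J$, this is a $(1/J,J^c,J^c)$-filter for a suitable absolute constant $c$. The procedure does nothing unless $K^{20}\le n$, and it only involves sampling, sorting and topological sorting. So it runs in expected polynomial time.
\end{proof}

\section{Orienting Almost All Edges}\label{sec:approx}

We now derive Theorem~\ref{thm:approx}, using Theorem~\ref{thm:filter} as a black box. We first make the error terms $A$ and $B$ much smaller than $1/\varepsilon$, while keeping the cost well below $n\log(1/\varepsilon)$.

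\begin{lemma}\label{lem:cheap}
There is an absolute constant $C$ such that, with $\beta(g)=2^{Cg^{2/3}}$, there is a $(2^{-g},\beta(g),\beta(g))$-filter of cost $O(g^{2/3}n)$ for every real $g\ge1$.
\end{lemma}

\begin{proof}
Let $q=\lceil g^{1/3}\rceil$ and $J=4^{q^2}$, so that $q/J\le2^{-q^2}$. A \emph{pass} over a guess $H$ applies the filter of Theorem~\ref{thm:filter} $q$ times, each time to the arcs that have not yet been returned, and outputs the union of the returned sets. The expected size of the output is at most $2^{-q^2}|H|+qJ^cr(H)$. The expected number of wrong arcs outside the output is at most $J^{-q}r(H)+2J^cn$.

Perform $q$ passes, the first over $H$ and each later one over the previous output. Let $H'$ be the last output. The input of every pass has at most $r(H)$ wrong arcs, so
\[
\E|H'|\le2^{-q^3}|H|+2qJ^cr(H)
\quad\text{and}\quad
\E\,r(H\setminus H')\le qJ^{-q}r(H)+2qJ^cn.
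\]
We have $qJ^{-q}\le2^{-q^3}\le2^{-g}$ and $2qJ^c=2^{O(q^2)}$. The cost is $O(q^2n)$.
\end{proof}

Since this cost is sublinear in $g$, it adds only a constant factor to a recursion that doubles $g$ by making two recursive calls. We use two such recursions. The first produces an initial guess.

\begin{lemma}\label{lem:rough}
For every $L\ge1$ there is a procedure of cost $O(Ln)$ that, given $F\subseteq E$, returns an orientation $H$ of $F$ with
\[
\E\,r(H)\le2^{-L}|F|+2^{O(L^{2/3})}n.
\]
\end{lemma}

\begin{proof}
Fix a constant $g_0\ge1$ such that $2+\beta(g)\le2^{g/2}$ for all $g\ge g_0$. Put $\zeta_0=0$ and
\[
g_{j+1}=2g_j-\log(2+\beta(g_j)),\qquad \zeta_{j+1}=2\zeta_j+\beta(g_j).
\]
Then $\frac32g_j\le g_{j+1}\le2g_j$, and $g_{j+1}/(2g_j)=1-O(g_j^{-1/3})$. As $\sum_jg_j^{-1/3}$ converges, it follows that $g_j=\Theta(2^j)$. Also, $\zeta_j\le2^j\beta(g_j)=2^{O(g_j^{2/3})}$. We construct procedures $\mathcal P_j$ that orient any set $F$ with at most $2^{-g_j}|F|+\zeta_jn$ wrong arcs in expectation.

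The procedure $\mathcal P_0$ queries $Mn$ independent uniform edges of $F$ (if $F$ is non-empty), and orients $F$ according to a linear order that agrees with the answers. Associate with each linear order on $V$ the indicator function of the edges that it orients wrongly. By Lemmas~\ref{lem:acyclic} and~\ref{lem:vc}, the expected proportion of wrong arcs is at most $\sqrt{8\ln(1+2M)/M}$. This is at most $2^{-g_0}$ if $M$ is a large enough constant.

The procedure $\mathcal P_{j+1}$ runs $\mathcal P_j$ to obtain an orientation $H$ of $F$. It applies the filter of Lemma~\ref{lem:cheap} with $g=g_j$ to obtain $H'\subseteq H$, and then reorients the edges of $H'$ by running $\mathcal P_j$ on them. Write $\var\relax$%
$\varepsilon=2^{-g_j}$, $\beta=\beta(g_j)$ and $\bar r=\E\,r(H)\le\varepsilon|F|+\zeta_jn$. Since $\varepsilon(1+\beta)\le1$, the expected number of wrong arcs at the end is at most
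\begin{align*}
(\varepsilon\bar r+\beta n)+\varepsilon(\varepsilon|F|+\beta\bar r)+\zeta_jn
&\le(2+\beta)\varepsilon^2|F|+(2\zeta_j+\beta)n\\
&=2^{-g_{j+1}}|F|+\zeta_{j+1}n.
\end{align*}

The costs satisfy $Q_0=O(n)$ and $Q_{j+1}\le2Q_j+O(2^{2j/3}n)$, so $Q_j=O(2^jn)=O(g_jn)$. It remains to take the least $j$ with $g_j\ge L$, for which $g_j=O(L)$.
\end{proof}

The second recursion reduces the number of wrong arcs that a filter leaves behind.

\begin{lemma}\label{lem:fine}
For every $L\ge1$ there is a $(2^{-L},2^{O(L^{2/3})},O(L))$-filter of cost $O(Ln)$.
\end{lemma}

\begin{proof}
Let $\varepsilon_j=2^{-2^j-1}$, so that $\varepsilon_{j+1}=2\varepsilon_j^2$. We construct $(\varepsilon_j,A_j,B_j)$-filters $\mathcal S_j$. For $\mathcal S_0$ we use Lemma~\ref{lem:cheap} with $g=2$.

Given a guess $H$, the filter $\mathcal S_{j+1}$ first applies Lemma~\ref{lem:cheap} with $g=2^{j+1}+2$, obtaining a set $H_1$. Note that $2^{-g}=\varepsilon_j^2$, and write $\beta_j=\beta(g)$. It then applies $\mathcal S_j$ to $H\setminus H_1$ to obtain $H_2$, applies $\mathcal S_j$ to $H_2$ to obtain $H_3$, and returns $H'=H_1\cup H_3$. With $r=r(H)$, we have
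\begin{align*}
\E|H'|&\le(\varepsilon_j^2|H|+\beta_jr)+\varepsilon_j(\varepsilon_j|H|+A_jr)+A_jr\\
&\le\varepsilon_{j+1}|H|+(2A_j+\beta_j)r.
\end{align*}
Both inputs to $\mathcal S_j$ are contained in $H\setminus H_1$, which has at most $\varepsilon_j^2r+\beta_jn$ wrong arcs in expectation. Hence
\[
\E\,r(H\setminus H')\le2\big(\varepsilon_j(\varepsilon_j^2r+\beta_jn)+B_jn\big)
\le\varepsilon_{j+1}r+(2B_j+2\varepsilon_j\beta_j)n.
\]
We may thus take $A_{j+1}=2A_j+\beta_j$ and $B_{j+1}=2B_j+2\varepsilon_j\beta_j$. Since $\log\beta_j=O(2^{2j/3})$, the product $\varepsilon_j\beta_j$ is bounded. It follows that $\log A_j=O(2^{2j/3})$ and $B_j=O(2^j)$. The costs again satisfy $Q_{j+1}\le2Q_j+O(2^{2j/3}n)$, so $Q_j=O(2^jn)$. Take $j=\lceil\log L\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
For a set $F$ of edges or arcs, let $\lambda(F)=\log(2+|F|/n)$. We work in rounds, starting with $F=E$. In each round we set $L=\lambda(F)$ and obtain an orientation $H$ of $F$ from Lemma~\ref{lem:rough}. We then obtain $H'\subseteq H$ from Lemma~\ref{lem:fine}. The arcs of $H\setminus H'$ are added to the output, and $F$ is replaced by the set of edges of $H'$.

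The round costs $O(Ln)$. As $2^{-L}|F|\le n$, it adds $O(Ln)$ wrong arcs to the output in expectation. For the same reason $\E\,r(H)\le2^{O(L^{2/3})}n$, and consequently $\E|H'|\le2^{O(L^{2/3})}n$. By Jensen's inequality, $\E\lambda(H')=O(L^{2/3})$. This is at most $L/2$ whenever $L$ exceeds a suitable constant $L_0$. As soon as $\lambda(F)\le L_0$, we query the $O(n)$ edges of $F$, add them to the output with their true directions, and stop.

Let $\Lambda_i$ be the value of $L$ in round $i$, with $\Lambda_i=0$ if there is no such round. Then $\E\Lambda_{i+1}\le\frac12\E\Lambda_i$, and so $\sum_i\E\Lambda_i\le2\lambda(E)$. The expected numbers of queries and of wrong arcs are therefore both $O(n\lambda(E))$. Finally, a round makes $O(L)$ calls to $\mathcal P_0$ and to the filter of Theorem~\ref{thm:filter}, so the expected running time is polynomial.
\end{proof}

\section{Sorting from an Approximate Orientation}\label{sec:finish}

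For width 1, and with $\log n$ in place of $\log(2+m/n)$, the next result is due to Lu, Ren, Sun and Zhang~\cite{LRSZ}. Jiang, Wang, Zhang and Zhang~\cite{JWZZ} extended the use of predicted orientations to larger widths. We follow the strategy of~\cite{LRSZ}, and give a full proof of the version that we need.

\begin{theorem}\label{thm:finish}
Given any orientation $H$ of $G$, the hidden orientation can be recovered in expected polynomial time with at most $r(H)+O(kn\log(2+m/n))$ expected queries, where $k$ is its width. The algorithm is always correct and does not need to know $k$.
\end{theorem}

\begin{proof}
For $A\subseteq V$, let $\prec_A$ be the strict reachability order of the hidden orientation of $G[A]$. For $v\in V$, let $P_v$ be the set of vertices $u$ with $(u,v)\in H$, and let $T_v\subseteq P_v$ consist of those $u$ for which this arc is right. If we know $T_v$ for all $v\in A$, then we know the direction of every edge of $G[A]$.

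Fix an integer $\kappa\ge1$. Call a set $Z$ \emph{$A$-thin} if $Z\subseteq A$ and $Z$ contains no antichain of $\prec_A$ of size $\kappa+1$. This property is preserved when $Z$ shrinks or $A$ grows. Given $\prec_A$, it can be tested in polynomial time, by Dilworth's theorem and bipartite matching. Note that a set which is not $A$-thin has a subset of size at most $\kappa+1$ which is not $A$-thin. Define
\[
A_0=\emptyset,\qquad A_{i+1}=\{v\in V: T_v\text{ is $A_i$-thin}\}.
\]
These sets involve no randomness, and $A_i\subseteq A_{i+1}$ by induction.

If $\kappa\ge k$, then $A_n=V$. To see this, suppose that $A_i\ne V$ and let $v$ be a $\prec_V$-minimal vertex outside $A_i$. Every vertex below $v$ lies in $A_i$. Hence $T_v\subseteq A_i$, and the orders $\prec_{A_i}$ and $\prec_V$ agree on $T_v$. So $v\in A_{i+1}$.

\medskip
We compute these sets in stages $i=0,\dots,n-1$. At the start of stage $i$ we know $A_i$, and we know $T_v$ for all $v\in A_i$. Each vertex $v$ scans the set $P_v$ once over the course of the algorithm, in a uniformly random order. Let $Z_v$ be the set of elements of $T_v$ scanned so far. In stage $i$, the vertex $v$ continues its scan for as long as $Z_v$ is $A_i$-thin and there are elements left. To scan $u$, it checks whether $u\prec_{A_i}z$ for some $z\in Z_v$. If so, then $u\in T_v$ by transitivity. If not, it queries the edge $uv$.

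If $Z_v$ is $A_i$-thin at the end of the stage, then the scan is complete, so $T_v=Z_v$ and $v\in A_{i+1}$. Otherwise $T_v$ is not $A_i$-thin, and $v\notin A_{i+1}$. So we have the information needed for the next stage.

\medskip
The wrong arcs of $H$ account for at most $r(H)$ queries. We claim that the $j$-th element $z$ of $T_v$ in the random order causes a query with probability at most $(2\kappa+1)/j$. Condition on the set $Z$ of the first $j$ elements of $T_v$, so that $z$ is uniform in $Z$. The element $z$ is scanned in the first stage $i$ for which $Z\setminus\{z\}$ is $A_i$-thin, if there is one. Let $\tau$ be the first stage for which $Z$ is $A_\tau$-thin, with $\tau=n$ if there is none. Then $z$ is not scanned after stage $\tau$.

Suppose that $z$ is scanned before stage $\tau$. Then $Z\setminus\{z\}$ is $A_{\tau-1}$-thin, while $Z$ is not. Fix a subset of $Z$ of size at most $\kappa+1$ that is not $A_{\tau-1}$-thin. This subset must contain $z$, which leaves at most $\kappa+1$ choices for $z$. Suppose instead that $z$ is scanned in stage $\tau$ and causes a query. Then $z$ is $\prec_{A_\tau}$-maximal in the $A_\tau$-thin set $Z$, which leaves at most $\kappa$ choices. This proves the claim.

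By concavity, the expected number of queries to right arcs is at most
\[
(2\kappa+1)\sum_{v\in V}\sum_{j=1}^{|P_v|}\frac1j
\le(2\kappa+1)\sum_{v\in V}\log(1+|P_v|)
\le(2\kappa+1)\,n\log(1+m/n).
\]
We run this procedure for $\kappa=1,2,4,\dots$ until $A_n=V$, without ever repeating a query. The last value of $\kappa$ is less than $2k$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:width} and~\ref{thm:main}]
Apply Theorem~\ref{thm:finish} to the orientation $H$ given by Theorem~\ref{thm:approx}. Since $\E\,r(H)=O(n\log(2+m/n))$, this proves Theorem~\ref{thm:width}. An orientation with a directed Hamiltonian path has width 1, and the path can be read off by topological sorting. This proves Theorem~\ref{thm:main}.
\end{proof}

\section{Conclusion}\label{sec:ccl}

We have shown that forbidding comparisons does not change the order of the worst-case expected number of comparisons needed for sorting, as long as the remaining comparisons determine the order. The constants in our proof are very large, and it would be good to have a practical algorithm.

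Randomness is used heavily, above all to find the wrong arcs from which the witnesses are drawn. We do not know whether it is necessary.

\begin{problem}
Is there a deterministic algorithm for generalised sorting that makes $\tilde O(n)$ queries?
\end{problem}

In the priced model of~\cite{CFGKRS}, each comparison has a known cost, and an algorithm is measured against the cost of the hidden Hamiltonian path. Theorem~\ref{thm:main} gives the optimal competitive ratio $O(\log n)$ when all costs are $1$ or $\infty$. Our method makes a linear number of queries in each filtering step, which is too many when the path uses only a few expensive edges.

\begin{problem}
Does sorting with arbitrary comparison costs admit a randomised algorithm with a polylogarithmic competitive ratio?
\end{problem}

\end{document}
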